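\documentclass{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathfrak{c}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[An exact $C^*$-algebra]{An exact $C^*$-algebra which embeds into
no nuclear $C^*$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in ZFC, an exact $C^*$-algebra of density $\omega_1$ acting on
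a separable Hilbert space which is not a subalgebra of any nuclear
$C^*$-algebra. Thus Kirchberg's characterization of exact $C^*$-algebras as
the subalgebras of nuclear ones fails at the first uncountable cardinal. The
algebra is not even a quotient of a subalgebra of a nuclear $C^*$-algebra,
and it has no completely isometric embedding into a nuclear operator space.
It is a split extension of $C^*_r(\F_2)$ by a $\Psi$-type algebra in the
sense of Ghasemi and Koszmider, that is, by an essential extension of
$\K(\ell_2(\omega_1))$ by $\K(\ell_2)$. Any separable unital exact algebra
which is not nuclear can take the place of $C^*_r(\F_2)$. We also obtain
residually finite dimensional examples and simple examples, both purely
infinite and with a unique trace. The construction is a noncommutative
version of the Luzin gap in the Cantor tree.
\end{abstract}

\maketitle

\section{Introduction}

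A branch of the binary tree consists of nodes of two kinds: those after which
it turns left and those after which it turns right. Given a family $Z$ of
branches, one may ask for a single set of nodes which predicts all these
turns, with finitely many errors on each branch. If $Z$ is countable, a
diagonal argument produces such a set. If $Z$ is uncountable there is none,
because infinitely many branches would be predicted correctly from the same
level on, and two of them split above that level. This is the standard
example of a Luzin gap (cf. \cite{todorcevic}).

Ghasemi and Koszmider \cite{gk} introduced a noncommutative counterpart of
almost disjoint families, such as the family of branches of a tree. Their
systems of almost matrix units $\TT$ generate, together with the compact
operators, the $\Psi$-type algebras $\A(\TT)$, which are essential extensions
$$0\rightarrow\K(\ell_2)\rightarrow\A(\TT)\rightarrow
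\K(\ell_2(\kappa))\rightarrow0.$$
They used them to show that a permanence property of stability, valid for
separable algebras, fails for very simple nonseparable extensions, and they
proposed a further study of such extensions (see also \cite{gk2}). In this
paper we use $\Psi$-type algebras to show that one of the main structure
theorems for $C^*$-algebras depends on separability.

Every subalgebra of a nuclear $C^*$-algebra is exact. For separable algebras
the converse is a theorem of Kirchberg: a separable exact $C^*$-algebra is a
quotient of a subalgebra of the CAR algebra \cite{kirchberg}, and it embeds
into the Cuntz algebra $\OO_2$ \cite{kp}. Exactness and nuclearity are both
local properties, and most of their theory makes no reference to the size of
the algebra. The embedding theorem is an exception, and it leaves the question
whether \emph{every} exact $C^*$-algebra embeds into a nuclear one. To our
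knowledge this question has remained open, also under additional
set-theoretic hypotheses. The answer is positive for reduced $C^*$-algebras
of exact discrete groups, where Kalantar and Kennedy \cite{kk} found a
canonical nuclear algebra inside the injective envelope, as had been
conjectured by Ozawa \cite{ozawa-boundaries}.

Our main result, Theorem \ref{main}, gives a negative answer in ZFC. For each
cardinal $\kappa$ with $\omega_1\leq\kappa\leq\cc$ we construct a $\Psi$-type
algebra as above and a split extension
$$0\rightarrow\A(\TT)\rightarrow\A\rightarrow C^*_r(\F_2)\rightarrow0
\leqno(*)$$
inside $\B(\ell_2)$ such that $\A$ is exact but is not a quotient of a
subalgebra of any nuclear $C^*$-algebra. Moreover, $\A$ does not embed
completely isometrically into any nuclear operator space. The density
$\omega_1$ is the smallest possible. The two ends of $(*)$ are as good as one
could ask: the ideal is of type I and approximately finite dimensional, and
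the quotient embeds into $\OO_2$. So embeddability into a nuclear algebra,
unlike exactness, is preserved neither by split extensions nor by increasing
unions of length $\omega_1$.

The free group plays no special role. A separable unital exact $C^*$-algebra
is nuclear if and only if all its split extensions by $\Psi$-type algebras
embed into nuclear algebras (Theorem \ref{characterization}). There are also
counterexamples which are residually finite dimensional, simple and purely
infinite, or simple with a unique trace (Corollary \ref{variants}). In
particular, separability cannot be removed from Ozawa's theorem that cones
over separable exact algebras embed into AF algebras \cite{ozawa-af}, and
there is no nonseparable version of the conjecture of
\cite{ozawa-boundaries}. We do not settle the separable case of that
conjecture, but we show that the nuclear algebra in Kirchberg's theorem
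cannot be chosen functorially (Corollary \ref{functor}).

The idea is as follows. We place a multiple of a fixed representation of
$\D=C^*_r(\F_2)$ at each node of the tree, and attach a copy of the compact
operators to each branch. Whenever the branch turns right, we rotate its copy
by a unitary which commutes with $\D$ and is built from free random matrices.
Two branches share only finitely many nodes, so the rotations do not affect
exactness. Now let $b$ be an element of an exact algebra containing all of
this. Together with finitely many operators attached to any one branch, $b$
can be approximated through matrices of some finite size. Infinitely many
branches have the same size, and two of them split at a very high node. At
that node $b$ is examined both with and without the rotation, and this forces
a suitable average of $b$ to almost commute with the commutant of $\D$. In
the limit we get a completely positive map of the larger algebra into $\D''$
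which fixes $\D$. No nuclear algebra admits such a map.

Several ingredients come from earlier work. Our system is a twisted version
of the Cantor tree system of \cite[Section 4]{gk}. Luzin gaps were used by
Choi, Farah and Ozawa \cite{cfo} to solve another problem on operator
algebras by a nonseparable example; see \cite{farah} for this circle of
methods. Testing exactness against large random or expanding matrices goes
back to work of Junge and Pisier \cite{jp} and of Haagerup and Thorbj\o rnsen
\cite{ht}. We use the strong convergence theorem of Collins and Male
\cite{cm}.

Section 2 collects the facts on exactness and on free unitaries that we need.
In Section 3 we define the twisted systems and their algebras. Section 4
contains the argument with two splitting branches. The main theorem and its
consequences are proved in Section 5.

Our terminology follows \cite{bo} and \cite{paulsen}. We put
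$\N=\{1,2,\dots\}$. For $z\in2^\N$ we write $z|k=(z(1),\dots,z(k))$, and
$|s|$ is the length of a finite sequence $s$. The symbol $\otimes$ denotes
the minimal tensor product, $\tr$ is the normalized trace of a matrix
algebra, and $\omega_\eta(x)=\langle x\eta,\eta\rangle$. We abbreviate
``completely positive contraction'' to c.p.c. A \emph{subquotient} of a
$C^*$-algebra is a quotient of one of its $C^*$-subalgebras. A subquotient of
a subquotient is again a subquotient.

\section{Preliminaries}

\subsection{Exact and nuclear algebras}

A $C^*$-algebra $A$ is exact if the functor $A\otimes(\cdot)$ preserves short
exact sequences.

\begin{definition}
A map $\Theta:X\rightarrow Y$ between operator spaces is cc-nuclear if it is
a point-norm limit of compositions $\psi\varphi$ of complete contractions
$\varphi:X\rightarrow M_m$ and $\psi:M_m\rightarrow Y$, where $m$ may vary.
If $X,Y$ are $C^*$-algebras and $\varphi,\psi$ can be chosen c.p.c., then
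$\Theta$ is cp-nuclear. An operator space is nuclear if its identity map is
cc-nuclear (see \cite{eor}).
\end{definition}

We use the following standard facts, for which we refer to \cite{bo} and
\cite{paulsen}. None of them requires separability.
\begin{enumerate}
\item[(F1)] A $C^*$-algebra is nuclear if and only if its identity map is
cp-nuclear. It is exact if and only if its faithful representations
$A\rightarrow\B(H)$ are cp-nuclear.
\item[(F2)] Nuclear algebras are exact. Exactness passes to subalgebras and
to minimal tensor products. Nuclearity passes to quotients, extensions and
inductive limits.
\item[(F3)] $A$ is nuclear if and only if $A^{**}$ is injective. A von
Neumann algebra is injective if and only if its commutant is. The algebra
$C^*_r(\F_2)$ is exact, and its bicommutant in $\B(\ell_2(\F_2))$ is not
injective.
\item[(F4)] A complete contraction from a subspace of an operator space into
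$\B(H)$ extends to a complete contraction on the whole space. The same holds
for c.p.c. maps on $C^*$-subalgebras. A complete contraction
$\psi:M_m\rightarrow\B(H)$ has the form $\psi(y)=R^*\sigma(y)S$, where
$\sigma$ is a representation and $R,S$ are contractions.
\end{enumerate}

The next two lemmas are well known.

\begin{lemma}\label{semisplit}
Suppose that $0\rightarrow I\rightarrow A\xrightarrow{\pi}Q\rightarrow0$ is a
short exact sequence with a c.p.c. section $\gamma:Q\rightarrow A$. If $I$
and $Q$ are exact, then so is $A$.
\end{lemma}
\begin{proof}
Let $J$ be an ideal of a $C^*$-algebra $C$. The bounded map
$(\id-\gamma\pi)\otimes\id$ sends $A\otimes C$ into $I\otimes C$, so the
kernel of $\pi\otimes\id$ is $I\otimes C$. Suppose that $x\in A\otimes C$
vanishes in $A\otimes(C/J)$. Its image in $Q\otimes C$ belongs to
$Q\otimes J$, and so lifts to some $y\in A\otimes J$. Then $x-y$ belongs to
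$I\otimes C$ and vanishes in $I\otimes(C/J)$. Hence $x-y\in I\otimes J$, and
$x\in A\otimes J$.
\end{proof}

\begin{lemma}\label{injective}
Suppose that $\pi:C\rightarrow\B(H)$ is a unital representation and
$M=\pi(C)''$. If $\pi$ is cp-nuclear as a map into $M$, then $M$ is
injective.
\end{lemma}
\begin{proof}
If $\psi:M_m\rightarrow M$ is c.p.c., then so is the map
$y\otimes x\mapsto\psi(y)x$ on $M_m\otimes M'$. Passing to the limit, we see
that $c\otimes x\mapsto\pi(c)x$ extends to a representation of
$C\otimes M'$. Let $\Lambda:C\otimes\B(H)\rightarrow\B(H)$ be a c.p.c.
extension of it. As $C\otimes1$ lies in the multiplicative domain of
$\Lambda$, the operators $\Lambda(1\otimes x)$ commute with $\pi(C)$. So
$x\mapsto\Lambda(1\otimes x)$ is a conditional expectation of $\B(H)$ onto
$M'$. Thus $M'$ is injective, and so is $M$.
\end{proof}

We also need an approximate form of the multiplicative domain argument.

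\begin{lemma}\label{multiplicative}
For every complete contraction $\psi:M_m\rightarrow\B(H)$ there is a c.p.c.
map $\theta:M_m\rightarrow\B(H)$ with the following property. If
$c_0,c,y\in M_m$ are contractions, $u\in\B(H)$ is a unitary,
$\|\psi(c_0)-1\|\leq\varepsilon^2$ and $\|\psi(c)-u\|\leq\varepsilon^2$, then
$$\|u^*\psi(y)u-\theta(c^*yc_0^*c)\|\leq5\varepsilon.$$
\end{lemma}
\begin{proof}
Write $\psi=R^*\sigma(\cdot)S$ as in (F4) and put $\theta=S^*\sigma(\cdot)S$.
We have
$$(\sigma(c)S-Ru)^*(\sigma(c)S-Ru)\leq2-2\operatorname{Re}(u^*\psi(c))
\leq2\varepsilon^2,$$
$$(\sigma(c_0)^*R-S)^*(\sigma(c_0)^*R-S)\leq2-2\operatorname{Re}\psi(c_0)
\leq2\varepsilon^2.$$
Therefore $\|Ru-\sigma(c)S\|\leq\sqrt2\,\varepsilon$ and
$$\|Su-\sigma(c_0^*c)S\|\leq\|(S-\sigma(c_0)^*R)u\|+\|Ru-\sigma(c)S\|
\leq2\sqrt2\,\varepsilon.$$
Since $u^*\psi(y)u=(Ru)^*\sigma(y)(Su)$ and $3\sqrt2<5$, the lemma follows.
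\end{proof}

\subsection{Partitions of unity made from free unitaries}

Let $\F_\infty$ be the free group on generators $g_{i,l}$ for $i,l\in\N$, and
let $\lambda$ be its left regular representation. By the theorem of Collins
and Male \cite{cm}, which builds on \cite{ht}, there are unitaries
$U^k_{i,l}\in M_k$ such that
$$\lim_{k\rightarrow\infty}\|p((U^k_{i,l})_{i,l})\|
=\|p((\lambda(g_{i,l}))_{i,l})\|$$
for every noncommutative $*$-polynomial $p$. In fact independent Haar
unitaries have this property almost surely. It says that $C^*_r(\F_\infty)$
embeds into $\prod_kM_k/\bigoplus_kM_k$, so it holds also for polynomials
with coefficients in a fixed matrix algebra.

We combine this with the inequality of Haagerup and Pisier \cite{hp}: if
$h_1,\dots,h_n$ freely generate a subgroup of $\F_\infty$ and $x_1,\dots,x_n$
are contractions, then
\begin{equation}\label{free}
\Big\|\sum_{i\leq n}x_i\otimes\lambda(h_i)\Big\|\leq2\sqrt n.
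\end{equation}

\begin{lemma}\label{partitions}
For every $d\geq2$ there are projections $q^{d,k}_{i,j}\in M_{dk}$, where
$k,i\in\N$ and $1\leq j\leq d$, such that $\sum_jq^{d,k}_{i,j}=1$ and the
following holds. For all $m,n\in\N$ there is $k_0\in\N$ such that
$$\Big|\frac1n\sum_{i\leq n}\tr\Big(\theta(x_i)
\Big(q^{d,k}_{i,j}-\frac1d\Big)\Big)\Big|\leq\frac{2d}{\sqrt n}$$
whenever $k\geq k_0$, $j\leq d$, $x_1,\dots,x_n\in M_m$ are contractions and
$\theta:M_m\rightarrow M_{dk}$ is a complete contraction.
\end{lemma}
\begin{proof}
Let $\zeta$ be a primitive $d$-th root of unity. The matrices
$f_j=\frac1d\sum_{l,l'\leq d}\zeta^{j(l-l')}e_{l,l'}$ are projections in
$M_d$ with sum $1$. Conjugating $f_j\otimes1$ by the unitary
$\operatorname{diag}(U^k_{i,1},\dots,U^k_{i,d})$ we obtain projections
$p^k_{i,j}\in M_d\otimes M_k$ such that $\sum_jp^k_{i,j}=1$ and
$$p^k_{i,j}-\frac1d=\frac1d\sum_{l\neq l'}\zeta^{j(l-l')}\,e_{l,l'}\otimes
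U^k_{i,l}(U^k_{i,l'})^*.$$
Let $q^{d,k}_{i,j}$ be the transpose of $p^k_{i,j}$. For the unit vector
$\Omega=(dk)^{-1/2}\sum_ae_a\otimes e_a$ and $y,p\in M_{dk}$ we have
$\tr(yp^{t})=\langle(y\otimes p)\Omega,\Omega\rangle$. As $\theta$ is a
complete contraction, this gives
\begin{align*}
\Big|\sum_{i\leq n}\tr\Big(\theta(x_i)\Big(q^{d,k}_{i,j}-\frac1d\Big)\Big)\Big|
&\leq\Big\|\sum_{i\leq n}x_i\otimes\Big(p^k_{i,j}-\frac1d\Big)\Big\|\\
&\leq\frac1d\sum_{l\neq l'}\Big\|\sum_{i\leq n}x_i\otimes
U^k_{i,l}(U^k_{i,l'})^*\Big\|.
\end{align*}
The last expression depends on neither $\theta$ nor $j$. For fixed
$l\neq l'$ the elements $g_{i,l}g_{i,l'}^{-1}$, $i\leq n$, are free. So by
\eqref{free}, for each fixed tuple $(x_1,\dots,x_n)$ the expression converges
to a limit not exceeding $2(d-1)\sqrt n$. As a function of the tuple it is
Lipschitz with a constant independent of $k$, and the tuples form a compact
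set. Hence for all sufficiently large $k$ it is at most $2d\sqrt n$ for all
tuples simultaneously.
\end{proof}

\subsection{$\Psi$-type algebras}

Following \cite{gk}, a family $\TT=\{T_{\alpha,\beta}:\alpha,\beta<\kappa\}$
of noncompact operators on a separable Hilbert space is called a \emph{system
of almost matrix units} if $T_{\alpha,\beta}^*-T_{\beta,\alpha}$ and
$T_{\alpha,\beta}T_{\beta',\gamma}-\delta_{\beta,\beta'}T_{\alpha,\gamma}$
are always compact. The $C^*$-algebra $\A(\TT)$ generated by $\TT$ and the
compact operators is said to be of \emph{$\Psi$-type}. By
\cite[Section 2.4]{gk} it is an essential extension of $\K(\ell_2(\kappa))$
by $\K(\ell_2)$, and it is scattered, of type I and approximately finite
dimensional. By (F2) it is nuclear.

\section{Twisting the Cantor tree system of almost matrix units}

In this section and the next we fix a separable infinite dimensional Hilbert
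space $H$, a $C^*$-algebra $\D\subseteq\B(H)$ containing the identity
operator, and a nonempty set $Z\subseteq2^\N$. We also fix a sequence
$r_1=1,r_2,r_3,\dots$ which is strongly dense in the unitary group of $\D'$.
An operator which commutes with every $r_j$ belongs to $\D''$.

With the projections from Lemma \ref{partitions}, put
$$V^{d,k}_i=\sum_{j\leq d}r_j\otimes q^{d,k}_{i,j}\in\B(H\otimes\C^{dk}).$$
This is a unitary which commutes with $\D\otimes1$.

For $d\geq2$, $i\in\N$ and a nonempty finite binary sequence $s$, let
$\HH_{d,i,s}$ be a copy of $H\otimes\C^{d|s|}$. The Hilbert space
$$\HH=\bigoplus_{d,i,s}\HH_{d,i,s}$$
is separable. Let $\rho:\D\rightarrow\B(\HH)$ be the representation which
acts as $a\otimes1$ on each summand. For each $d\geq2$ fix an orthogonal
decomposition $\ell_2=\bigoplus_{k\in\N}L_{d,k}$, where $L_{d,k}$ has
dimension $dk$ and is identified with $\C^{dk}$.

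\begin{definition}\label{isometries}
Let $\Sigma=Z\times\{2,3,\dots\}\times\N$. For $\sigma=(z,d,i)\in\Sigma$ let
$W_\sigma:H\otimes\ell_2\rightarrow\HH$ be the isometry which maps
$H\otimes L_{d,k}$ onto $\HH_{d,i,z|k}$, for each $k\in\N$, by means of
\begin{itemize}
\item the identity, if $z(k+1)=0$,
\item the unitary $V^{d,k}_i$, if $z(k+1)=1$.
\end{itemize}
\end{definition}

\begin{lemma}\label{relations}
Suppose that $\sigma=(z,d,i)$ and $\tau=(z',d',i')$ are distinct elements of
$\Sigma$. Then
\begin{enumerate}
\item $\rho(a)W_\sigma=W_\sigma(a\otimes1)$ for every $a\in\D$,
\item $W_\sigma^*W_\tau=0$ if $(d,i)\neq(d',i')$,
\item $(c\otimes1)W_\sigma^*W_\tau$ is compact for every $c\in\K(H)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two items are immediate from the definition. For (3) we may assume
that $(d,i)=(d',i')$, so that $z\neq z'$. Let $P$ be the projection onto the
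sum of those $L_{d,k}$ for which $z|k=z'|k$. It has finite rank, and
$(c\otimes1)W_\sigma^*W_\tau=(c\otimes P)W_\sigma^*W_\tau$.
\end{proof}

\begin{definition}\label{algebras}
Let $(e_{m,m'})$ be the matrix units of $\K(H)$ with respect to an
orthonormal basis. The twisted Cantor tree system is
$$\TT=\{W_\sigma(e_{m,m'}\otimes1)W_\tau^*:
(\sigma,m),(\tau,m')\in\Sigma\times\N\}.$$
We put $\A(\D,Z)=\A(\TT)+\rho(\D)$. By $\A^\circ(\D,Z)$ we denote the
$C^*$-algebra generated by $\rho(\D)$ and the operators
$$W_{z,d,i}(c\otimes1)W_{z,d,i'}^*\qquad
(z\in Z,\ d\geq2,\ i,i'\in\N,\ c\in\K(H)).$$
\end{definition}

\begin{proposition}\label{exact}
The family $\TT$ is a system of almost matrix units whose index set has
cardinality $\max(\omega,|Z|)$. The set $\A(\D,Z)$ is a $C^*$-algebra
containing $\A^\circ(\D,Z)$, and there is a split exact sequence
$$0\rightarrow\A(\TT)\rightarrow\A(\D,Z)\rightarrow\D\rightarrow0.$$
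If $\D$ is exact, then $\A(\D,Z)$ and $\A^\circ(\D,Z)$ are exact.
\end{proposition}
\begin{proof}
The members of $\TT$ are partial isometries of infinite rank. The relations
modulo compact operators follow from $W_\sigma^*W_\sigma=1$ and Lemma
\ref{relations} (3). They show that $\A(\TT)$ is the closed span of
$\K(\HH)$ and the operators $W_\sigma(c\otimes1)W_\tau^*$ for $c\in\K(H)$.
By Lemma \ref{relations} (1), multiplication by elements of $\rho(\D)$
preserves $\A(\TT)$. So $\A(\D,Z)$ is a $C^*$-algebra in which $\A(\TT)$ is
an ideal, and it contains the generators of $\A^\circ(\D,Z)$.

Let $P_d$ be the projection onto $\bigoplus_{i,s}\HH_{d,i,s}$. The $P_d$
converge strongly to $0$, and for each $\sigma$ we have $P_dW_\sigma=0$ for
all but one $d$. Hence $\|P_dx\|\rightarrow0$ for each $x\in\A(\TT)$. On the
other hand $\|P_d\rho(a)\|=\|a\|$. Thus $\rho(\D)\cap\A(\TT)=\{0\}$, which
gives the split sequence. The last assertion follows from Lemma
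\ref{semisplit} and (F2).
\end{proof}

\section{Nuclear maps and the twisted systems}

For $y\in\B(\HH)$ let $y_{d,i,s}\in\B(H\otimes\C^{d|s|})$ denote the
compression of $y$ to $\HH_{d,i,s}$. For $d\geq2$ and a nonempty binary
sequence $s$ define
$$E_{d,s}:\B(\HH)\rightarrow\B(H),\qquad
E_{d,s}(y)=\frac1{d^6}\sum_{i\leq d^6}(\id\otimes\tr)(y_{d,i,s}).$$
These maps are unital and completely positive, and $E_{d,s}(\rho(a))=a$ for
all $a\in\D$.

\begin{definition}\label{cover-def}
A nuclear cover of $\A^\circ(\D,Z)$ is a cc-nuclear map
$\Theta:B\rightarrow\B(\HH)$, defined on an operator space $B$, such that
every unitary of $\A^\circ(\D,Z)$ is the image of a contraction in $B$.
\end{definition}

The following lemma is the only place where the uncountability of $Z$ is
used.

\begin{lemma}\label{splitting}
Suppose that $Z$ is uncountable and that $\Theta:B\rightarrow\B(\HH)$ is a
nuclear cover of $\A^\circ(\D,Z)$. Let $F$ be a finite set of contractions in
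$B$, let $X$ be a finite set of unit vectors in $H$, and let $d\geq2$. Then
there is a nonempty binary sequence $s$ such that
$$\big|\omega_{r_j\xi}\big(E_{d,s}(\Theta(b))\big)
-\omega_\xi\big(E_{d,s}(\Theta(b))\big)\big|\leq\frac{32}{d}$$
for all $b\in F$, $\xi\in X$ and $j\leq d$.
\end{lemma}
\begin{proof}
Put $n=d^6$, $\varepsilon=d^{-2}$ and $Y=\{r_j\xi:j\leq d,\ \xi\in X\}$. Note
that $X\subseteq Y$. Fix a unit vector $e\in H$.

We first treat each $z\in Z$ separately. By Lemma \ref{relations} (2) the row
$W_z=(W_{z,d,1},\dots,W_{z,d,n})$ is an isometry of $H^n\otimes\ell_2$ into
$\HH$. For $i\leq n$ and $\eta\in Y$ choose a unitary $w$ on $H^n$ such that
$w-1$ has finite rank and $w$ sends $(e,0,\dots,0)$ to the vector which has
$\eta$ in the $i$-th place and $0$ elsewhere. Then
$$u_{z,i,\eta}=1+W_z((w-1)\otimes1)W_z^*$$
is a unitary of $\A^\circ(\D,Z)$, and
\begin{equation}\label{move}
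u_{z,i,\eta}W_{z,d,1}(e\otimes v)=W_{z,d,i}(\eta\otimes v)
\qquad(v\in\ell_2).
\end{equation}
Choose contractions $c_0,c_{z,i,\eta}\in B$ with $\Theta(c_0)=1$ and
$\Theta(c_{z,i,\eta})=u_{z,i,\eta}$. There are $m(z)\in\N$ and complete
contractions $\varphi_z:B\rightarrow M_{m(z)}$ and
$\psi_z:M_{m(z)}\rightarrow\B(\HH)$ such that $\psi_z\varphi_z$ is within
$\varepsilon^2$ of $\Theta$ on the finite set
$$F\cup\{c_0\}\cup\{c_{z,i,\eta}:i\leq n,\ \eta\in Y\}.$$
Lemma \ref{multiplicative}, applied to $\psi_z$, provides a single c.p.c. map
$\theta_z:M_{m(z)}\rightarrow\B(\HH)$ and contractions
$x_{z,i,\eta,b}\in M_{m(z)}$ such that
\begin{equation}\label{model}
\|u_{z,i,\eta}^*\Theta(b)u_{z,i,\eta}-\theta_z(x_{z,i,\eta,b})\|
\leq5\varepsilon+\varepsilon^2\leq6\varepsilon
\end{equation}
for all $i\leq n$, $\eta\in Y$ and $b\in F$.

Since $Z$ is uncountable, there is $m$ such that $m(z)=m$ for infinitely many
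$z$. Let $k_0$ be given by Lemma \ref{partitions} for $d$, $m$ and $n$. Two
of these points $z$ agree on their first $k_0$ coordinates. Let $s$ be their
longest common initial segment, and let $k=|s|\geq k_0$. Call the two points
$z_0$ and $z_1$, in such a way that $z_0(k+1)=0$ and $z_1(k+1)=1$. We show
that $s$ is as required.

Fix $b\in F$, and write $q_{i,j}=q^{d,k}_{i,j}$ and $V_i=V^{d,k}_i$. For
$i\leq n$ and $\eta\in Y$ consider the following elements of $M_{dk}$:
$$y^0_i(\eta)=(\omega_\eta\otimes\id)\big(\Theta(b)_{d,i,s}\big),\qquad
y^1_i(\eta)=(\omega_\eta\otimes\id)\big(V_i^*\,\Theta(b)_{d,i,s}\,V_i\big).$$
For $\delta\in\{0,1\}$ put
$\nu^\delta(\eta)=\frac1n\sum_{i\leq n}\tr(y^\delta_i(\eta))$. Thus
\begin{equation}\label{nu}
\nu^0(\eta)=\omega_\eta\big(E_{d,s}(\Theta(b))\big).
\end{equation}

\noindent{\bf Claim.} For $\delta\in\{0,1\}$, $\eta\in Y$ and $j\leq d$ we
have
$$\Big|\frac1n\sum_{i\leq n}\tr\big(y^\delta_i(\eta)q_{i,j}\big)
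-\frac{\nu^\delta(\eta)}{d}\Big|\leq\frac8{d^2}.$$

\noindent{\it Proof of the Claim.} Let $z=z_\delta$, and define an isometry
$J:\C^{dk}=L_{d,k}\rightarrow\HH$ by $Jv=W_{z,d,1}(e\otimes v)$. By
\eqref{move} and Definition \ref{isometries}, the vector $u_{z,i,\eta}Jv$
lies in $\HH_{d,i,s}$. It equals $\eta\otimes v$ if $\delta=0$, and
$V_i(\eta\otimes v)$ if $\delta=1$. Consequently
$$J^*u_{z,i,\eta}^*\Theta(b)u_{z,i,\eta}J=y^\delta_i(\eta).$$
So by \eqref{model} the complete contraction
$\theta=J^*\theta_z(\cdot)J:M_m\rightarrow M_{dk}$, which does not depend on
$i$, satisfies
$\|y^\delta_i(\eta)-\theta(x_{z,i,\eta,b})\|\leq6\varepsilon$ for all
$i\leq n$. As $k\geq k_0$ and $\|q_{i,j}-\frac1d\|\leq1$, Lemma
\ref{partitions} shows that the quantity in the Claim is at most
$2d/\sqrt n+6\varepsilon=8/d^2$. This proves the Claim.

Now let $\xi\in X$ and $j\leq d$. By the definition of $V_i$ we have
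$V_i(\xi\otimes q_{i,j}v)=r_j\xi\otimes q_{i,j}v$ for all $v\in\C^{dk}$.
Hence $q_{i,j}y^1_i(\xi)q_{i,j}=q_{i,j}y^0_i(r_j\xi)q_{i,j}$, and so
$$\tr\big(y^1_i(\xi)q_{i,j}\big)=\tr\big(y^0_i(r_j\xi)q_{i,j}\big).$$
Applying the Claim with $(\delta,\eta)=(1,\xi)$ and with
$(\delta,\eta)=(0,r_j\xi)$, we obtain
$$|\nu^0(r_j\xi)-\nu^1(\xi)|\leq\frac{16}{d}.$$
The number $\nu^1(\xi)$ does not depend on $j$, and $r_1=1$. Therefore
$|\nu^0(r_j\xi)-\nu^0(\xi)|\leq32/d$, which by \eqref{nu} is the required
inequality.
\end{proof}

\begin{proposition}\label{expectation}
Suppose that $Z$ is uncountable and that $\Theta:B\rightarrow\B(\HH)$ is a
nuclear cover of $\A^\circ(\D,Z)$. Then there is a unital completely positive
map $E:\B(\HH)\rightarrow\B(H)$ such that $E(\rho(a))=a$ for all $a\in\D$ and
$E(\Theta(B))\subseteq\D''$.
\end{proposition}
\begin{proof}
Direct the triples $(F,X,d)$ from Lemma \ref{splitting} by inclusion in the
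first two coordinates and by size in the third. For each triple choose $s$ as
in that lemma, and let $E$ be a cluster point of the resulting net of maps
$E_{d,s}$ in the point-ultraweak topology. Then $E$ is unital and completely
positive, and $E\rho=\id_{\D}$. For every contraction $b\in B$, every unit
vector $\xi\in H$ and every $j\in\N$ we have
$$\omega_\xi\big(r_j^*E(\Theta(b))r_j\big)
=\omega_\xi\big(E(\Theta(b))\big).$$
So $E(\Theta(b))$ commutes with all the $r_j$, and belongs to $\D''$.
\end{proof}

\begin{corollary}\label{superalgebra}
Suppose that $Z$ is uncountable and that $B$ is an exact $C^*$-algebra
containing $\A^\circ(\D,Z)$. Then there is a c.p.c. map
$\Phi:B\rightarrow\D''$ such that $\Phi(\rho(a))=a$ for all $a\in\D$.
\end{corollary}
\begin{proof}
Represent $B$ faithfully on a Hilbert space $K$. Extend the inclusion of
$\A^\circ(\D,Z)$ into $\B(\HH)$ to a c.p.c. map on $\B(K)$, and let $\Theta$
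be its restriction to $B$. By (F1) this is a nuclear cover. Put
$\Phi=E\Theta$, where $E$ is given by Proposition \ref{expectation}.
\end{proof}

\section{The final construction}

\begin{proposition}\label{no-embedding}
Suppose that $Z\subseteq2^\N$ is uncountable, $\D\subseteq\B(H)$ is exact and
$\D''$ is not injective. Then the exact $C^*$-algebra $\A^\circ(\D,Z)$
\begin{enumerate}
\item is not a subquotient of any nuclear $C^*$-algebra,
\item has no completely isometric embedding into a nuclear operator space.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\A^\circ=\A^\circ(\D,Z)$ and $M=\D''$.

(1) Suppose that $B$ is a nuclear $C^*$-algebra, $C\subseteq B$ is a
subalgebra and $\pi:C\rightarrow\A^\circ$ is a surjective $*$-homomorphism.
By adjoining a new unit, we may assume that $B$ and $C$ have a common unit.
Extend $\pi$ to a c.p.c. map $\Theta:B\rightarrow\B(\HH)$. Contractions lift
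along $\pi$ to contractions, and $\Theta$ is cp-nuclear because $B$ is
nuclear. So $\Theta$ is a nuclear cover. Let $E$ be given by Proposition
\ref{expectation}. Then $E\Theta:B\rightarrow M$ is c.p.c., and it is
cp-nuclear as a map into $M$, again because $B$ is nuclear. Its restriction
to $\pi^{-1}(\rho(\D))$ equals $\rho^{-1}\pi$, which is a unital
representation with range $\D$. By Lemma \ref{injective} the algebra $M$ is
injective, a contradiction.

(2) Suppose that $\iota:\A^\circ\rightarrow B$ is a complete isometry into a
nuclear operator space. By (F4) there is a complete contraction
$\Theta:B\rightarrow\B(\HH)$ with $\Theta\iota=\id$. It is a nuclear cover.
Let $E$ be given by Proposition \ref{expectation}, so that $E\Theta$ maps $B$
into $M$ and $E\Theta\iota\rho=\id_{\D}$.

The map $\iota\rho:\D\rightarrow B$ is a point-norm limit of compositions
$\psi_\alpha\varphi_\alpha$ of complete contractions through matrix algebras.
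Extend each $\varphi_\alpha$ to a complete contraction
$\tilde\varphi_\alpha$ on $\B(H)$, and let $\Lambda:\B(H)\rightarrow M$ be a
point-ultraweak cluster point of the maps
$E\Theta\psi_\alpha\tilde\varphi_\alpha$. Then $\Lambda$ is a complete
contraction which fixes $\D$. In particular it is unital, and hence
completely positive. Since $\D$ is exact, the inclusion
$\D\rightarrow\B(H)$ is cp-nuclear. Composing it with $\Lambda$ shows that
the inclusion $\D\rightarrow M$ is cp-nuclear. Once more Lemma
\ref{injective} gives a contradiction.
\end{proof}

\begin{theorem}\label{main}
For every cardinal $\kappa$ with $\omega_1\leq\kappa\leq\cc$ there is a
unital exact $C^*$-algebra $\A\subseteq\B(\ell_2)$ of density $\kappa$ which
is not a subquotient of any nuclear $C^*$-algebra and has no completely
isometric embedding into a nuclear operator space. It is a split extension of
$C^*_r(\F_2)$ by a $\Psi$-type algebra, which is in turn an essential
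extension of $\K(\ell_2(\kappa))$ by $\K(\ell_2)$.
\end{theorem}
\begin{proof}
Let $\D=C^*_r(\F_2)$ act on $H=\ell_2(\F_2)$, choose $Z\subseteq2^\N$ of
cardinality $\kappa$, and put $\A=\A(\D,Z)$. By (F3) and Proposition
\ref{exact} this is an exact algebra with the stated structure, acting on the
separable space $\HH$. It has $\kappa$ generators and has
$\K(\ell_2(\kappa))$ as a subquotient, so its density is $\kappa$. As
$\A^\circ(\D,Z)\subseteq\A$, the remaining assertions follow from (F3) and
Proposition \ref{no-embedding}.
\end{proof}

For countable $Z$ the algebra $\A(C^*_r(\F_2),Z)$ is separable and exact, and
so embeds into $\OO_2$ by \cite{kp}. Thus it embeds into a nuclear algebra
precisely when the turns of the branches in $Z$ can be predicted, in the
sense of the introduction.

\begin{theorem}\label{characterization}
The following are equivalent for a separable unital exact $C^*$-algebra $\D$:
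\begin{enumerate}
\item $\D$ is nuclear,
\item every split extension of $\D$ by a $\Psi$-type algebra embeds into a
nuclear $C^*$-algebra.
\end{enumerate}
\end{theorem}
\begin{proof}
If $\D$ is nuclear, then all these extensions are nuclear by (F2). Suppose
that $\D$ is not nuclear, so that $\D^{**}$ is not injective. The algebra
$\D^{**}$ is a direct product of algebras of the form $\pi(\D)''$ with $\pi$
cyclic, and products of injective algebras are injective. So $\pi(\D)''$
fails to be injective for some cyclic $\pi$. Adding a faithful unital
representation on a separable space to $\pi$, we may regard $\D$ as a unital
subalgebra of $\B(H)$, with $H$ separable, in such a way that $\pi(\D)''$ is
a direct summand of $\D''$. Then $\D''$ is not injective. By Propositions
\ref{exact} and \ref{no-embedding}, the algebra $\A(\D,Z)$ contradicts (2)
for any uncountable $Z$.
\end{proof}

The property of not being a subquotient of a nuclear algebra passes from an
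algebra to any algebra which contains it or maps onto it. This allows us to
impose further conditions on the example.

\begin{corollary}\label{variants}
Each of the following classes contains a unital, separably represented, exact
$C^*$-algebra of density $\omega_1$ which is not a subquotient of any nuclear
$C^*$-algebra:
\begin{enumerate}
\item the subalgebras of countable products of matrix algebras,
\item the simple algebras with a unique tracial state,
\item the simple purely infinite algebras.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $\A^\circ=\A^\circ(\D,Z)$, where $\D=C^*_r(\F_2)$ and $|Z|=\omega_1$. All
the algebras below are exact, have density at most $\omega_1$ and have
$\A^\circ$ as a subquotient. So they are not subquotients of nuclear
algebras, and by \cite{kp} they are not separable.

(1) Consider the following generators of $\A^\circ$: the operators $\rho(a)$
for $a$ in a countable dense subset of $\D$ containing $1$, and the operators
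$W_{z,d,i}(e_{m,m'}\otimes1)W_{z,d,i'}^*$. Divide them into countably many
classes, putting two generators into the same class if they differ only in
$z$. Each of the spaces $\bigoplus_i\HH_{d,i,s}$ is invariant under
$\A^\circ$. The restrictions of the members of one class to such a space take
at most three values, since they depend only on whether $z$ extends $s$ and
on $z(|s|+1)$.

Let $C=C_0((0,1],\A^\circ)$. Restriction to these countably many spaces
induces $*$-homomorphisms $\pi_p$ on $C$, for $p\in\N$, such that
$\|x\|=\sup_p\|\pi_p(x)\|$. The algebra $C$ is generated by the functions
$t\mapsto tg$, where $g$ is one of the generators above. Enumerate the
$*$-polynomials with complex rational coefficients and no constant term. Let
$G_N$ be the set of values of the first $N$ polynomials at those functions
for which $g$ lies in the first $N$ classes. The sets $G_N$ increase, their
union is dense in $C$, and each $\pi_p(G_N)$ is finite.

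Each $\pi_p(C)$ is a cone, and so is quasidiagonal \cite{voiculescu}. Hence
there are c.p.c. maps $\varphi_{p,N}:\pi_p(C)\rightarrow M_{k(p,N)}$ which
are multiplicative and isometric on $\pi_p(G_{p+N})$ up to an error of
$1/(p+N)$. The c.p.c. map
$$\varphi=(\varphi_{p,N}\pi_p)_{p,N}:C\rightarrow\prod_{p,N}M_{k(p,N)}$$
is then an isometric $*$-homomorphism modulo the ideal
$I=\bigoplus_{p,N}M_{k(p,N)}$. So $\varphi(C)+I$ is an extension of $C$ by
$I$ with a c.p.c. section. By Lemma \ref{semisplit} it is exact, and so is
its unitization $R$. This proves (1), as $\A^\circ$ is a quotient of $C$.

(2) The algebra $R$ has a faithful tracial state $\tau$, obtained as a convex
combination of the traces of the blocks, and its GNS space is separable. Let
$S$ be the reduced free product of $(R\oplus R,\frac12(\tau\oplus\tau))$ and
$\C^3$ with the uniform state. It contains $R$ and acts on a separable
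Hilbert space. Reduced free products of exact algebras are exact
\cite{dykema}. By Avitzour's theorem \cite{avitzour}, a reduced free product
with respect to faithful traces is simple and has a unique tracial state
provided that the first factor contains a unitary $a$ and the second contains
unitaries $b,c$ such that $a,b,c$ and $b^*c$ have trace zero. Here we can
take $a=(1,-1)$, $b=(1,\zeta,\zeta^2)$ and $c=b^2$, where $\zeta$ is a
primitive cube root of unity.

(3) The algebra $S\otimes\OO_2$ is exact, simple and purely infinite (see
\cite[Section 4.1]{rordam}).
\end{proof}

The last consequence is a statement about separable algebras only.

\begin{corollary}\label{functor}
There is no functor $N$ from the category of separable unital exact
$C^*$-algebras and unital embeddings to the category of nuclear
$C^*$-algebras and $*$-homomorphisms which admits a natural family of
embeddings $A\rightarrow N(A)$.
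\end{corollary}
\begin{proof}
Suppose that $N$ is such a functor, and let $\A$ be as in Theorem \ref{main}.
The separable unital subalgebras $A$ of $\A$ form a directed family with
union $\A$. The inductive limit of the algebras $N(A)$ is nuclear by (F2). By
naturality, the isometric maps $A\rightarrow N(A)$ combine to an embedding of
$\A$ into this limit, which is impossible.
\end{proof}

\end{document}
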